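\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\diff}{\mathrm{d}}
\newcommand{\imag}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Tope}{\mathbf T}
\newcommand{\Uop}{\mathbf U}
\newcommand{\Vop}{\mathbf V}
\newcommand{\Pop}{\mathbf P}
\newcommand{\Rop}{\mathbf R}
\newcommand{\id}{\mathbf I}
\newcommand{\calW}{\mathcal W}
\newcommand{\calG}{\mathcal G}
\newcommand{\calC}{\mathcal C}
\newcommand{\AC}{\mathrm{AC}}
\newcommand{\Mob}{\text{\rm M\"ob}}
\DeclareMathOperator{\covol}{covol}
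\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Lattice-crosses and Kleinian groups]
{The Klein-Gordon equation, lattice-crosses, and dynamics of Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hedenmalm and Montes-Rodr\'\i{}guez showed that a lattice-cross with spacings
$\alpha,\beta$ is a uniqueness set for the Fourier transforms of absolutely
continuous measures on the hyperbola $xy=1$ exactly when $\alpha\beta\le1$.
We solve the corresponding problem in every dimension, for the graph of the
inversion $t\mapsto t/|t|^2$ of $\R^n$. For $n=2$, this is the complex
hyperbola $zw=1$. The two lattices of the cross determine two groups of
parabolic M\"obius maps. Uniqueness holds if and only if these generate a
discrete group which is their free product, and otherwise the defect is
infinite-dimensional. For $n\ge2$, density does not decide the matter.
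The main step is a theorem on arbitrary Kleinian groups: if $G_1*G_2$ is
discrete, then the bounded automorphic functions of $G_1$ and of $G_2$
together span a weak-star dense subspace of $L^\infty$ on the sphere.
For the matrix hyperbola, and for indefinite inversions in at least three
variables, no lattice-cross is a uniqueness set.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Heisenberg uniqueness pairs}
We normalize the Fourier transform of a finite complex Borel measure $\mu$
on $\R^N$ by
\[
\hat\mu(\xi):=\int_{\R^N}\e^{\imag\pi\langle x,\xi\rangle}\diff\mu(x).
\]
For a smooth submanifold $\Gamma\subset\R^N$ and a set $\Lambda\subset\R^N$,
we write $\AC(\Gamma;\Lambda)$ for the space of those $\mu$ which are
absolutely continuous with respect to surface measure on $\Gamma$ and have
$\hat\mu=0$ on $\Lambda$.

\begin{defn}
The pair $(\Gamma,\Lambda)$ is a \emph{Heisenberg uniqueness pair} if
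$\AC(\Gamma;\Lambda)=\{0\}$.
\end{defn}

This notion and its basic example come from \cite{HM1}.

\begin{thm}[Hedenmalm, Montes-Rodr\'\i{}guez]
\label{thm-HM}
Let $\alpha,\beta>0$. The hyperbola $xy=1$ and the set
$(\alpha\Z\times\{0\})\cup(\{0\}\times\beta\Z)$ form a Heisenberg uniqueness
pair if and only if $\alpha\beta\le1$.
\end{thm}

For $\alpha\beta>1$, the space $\AC(\Gamma;\Lambda)$ has infinite dimension
\cite{CHM}. Halves of the cross and single branches of the hyperbola are the
subject of \cite{HM2,HM3}, and the critical case leads to the hyperbolic
Fourier series of \cite{HM4}. Translated crosses were studied by Giri and
Rawat \cite{GR}, Radchenko and Ramos \cite{RR}, and Wan \cite{Wan}, while
Miheisi \cite{Mih} found a sufficient condition for the analogous completeness
of the powers of two inner functions. All of this is one-dimensional.
In higher dimensions there are results for unions of hyperplanes, such as those
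of Gr\"ochenig and Jaming \cite{GJ}, but we know of no earlier characterization
of the lattice-crosses of uniqueness for a manifold of dimension greater than
one.

The proof of Theorem \ref{thm-HM} rests on a Gauss-type map of an interval.
In the critical case, it depends on the invariant measure
$(1-x^2)^{-1}\diff x$ having infinite mass, a point stressed in \cite{HM2}.
Our aim is to find the principle behind the threshold $\alpha\beta\le1$ and to
prove it in all dimensions.

\subsection{The hyperbola in $n$ dimensions and the Klein-Gordon equation}
Let $\iota(t):=t/|t|^2$ be the inversion of $\R^n$, and put
\[
\Gamma_n:=\{(t,\iota(t)):\,t\in\R^n\setminus\{0\}\}\subset\R^n\times\R^n.
\]
Then $\Gamma_1$ is the usual hyperbola, and $\Gamma_2$ becomes the complex
hyperbola $zw=1$ after conjugation of the second coordinate. The manifold
$\Gamma_n$ is cut out by the equations $\langle x,y\rangle=1$ and
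$x_jy_k=x_ky_j$. Hence $\mu$ is supported on $\Gamma_n$ precisely when
$u(\xi,\eta)=\hat\mu(\xi,\eta)$ solves
\[
\sum_{j=1}^n\partial_{\xi_j}\partial_{\eta_j}u+\pi^2u=0,\qquad
\partial_{\xi_j}\partial_{\eta_k}u=\partial_{\xi_k}\partial_{\eta_j}u.
\]
The first equation is the Klein-Gordon equation of signature $(n,n)$ in
characteristic coordinates. The others are void when $n=1$.

\subsection{The lattice-cross and its M\"obius group}
Let $\Lambda_1,\Lambda_2\subset\R^n$ be lattices of full rank, and let
$\xi^0,\eta^0\in\R^n$. We call
\begin{equation}
\label{eq-cross}
\Lambda:=\big((\xi^0+\Lambda_1)\times\{0\}\big)\cup
\big(\{0\}\times(\eta^0+\Lambda_2)\big)
\end{equation}
a \emph{lattice-cross}. Its \emph{period lattices} are
\[
L_i:=\{\ell\in\R^n:\,\langle\ell,\xi\rangle\in2\Z\text{ for all }
\xi\in\Lambda_i\},\qquad i=1,2.
\]
They give rise to two groups of M\"obius maps of $\R^n\cup\{\infty\}$,
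\begin{equation}
\label{eq-groups}
G_1:=\{t\mapsto t+\ell:\,\ell\in L_1\},\qquad
G_2:=\{t\mapsto\iota(\iota(t)+\ell):\,\ell\in L_2\}.
\end{equation}

\begin{defn}
Let $G_1,G_2$ be subgroups of a Lie group, and let $G$ be the group they
generate. The pair $(G_1,G_2)$ is \emph{free} if the natural map
$G_1*G_2\to G$ is injective, and \emph{discrete} if $G$ is discrete.
\end{defn}

Our first main result is the following.

\begin{thm}
\label{thm-main}
Fix $n\ge1$ and a lattice-cross \eqref{eq-cross}. Then $(\Gamma_n,\Lambda)$
is a Heisenberg uniqueness pair if and only if the pair \eqref{eq-groups} is
free and discrete. In all other cases, $\AC(\Gamma_n;\Lambda)$ contains an
infinite-dimensional space of measures with $C^\infty$ densities.
\end{thm}

In particular, the translations $\xi^0,\eta^0$ play no role. The proof is
completed in Section \ref{sec-spanning}, where we also derive the next
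corollary. We write $v_n$ for the volume of the unit ball in $\R^n$.

\begin{cor}
\label{cor-density}
Fix $n\ge1$, and consider lattice-crosses \eqref{eq-cross}.

\noindent{\rm(a)} If $(\Gamma_n,\Lambda)$ is a Heisenberg uniqueness pair, then
$\covol(L_1)\covol(L_2)\ge v_n^2$. Moreover, $|\ell_1||\ell_2|\ge4$ whenever
$\ell_1\in L_1$ and $\ell_2\in L_2$ are nonzero and parallel.

\noindent{\rm(b)} Suppose that $|\ell_1||\ell_2|\ge2(1+\cos\vartheta)$ for all
nonzero $\ell_1\in L_1$ and $\ell_2\in L_2$, where $\vartheta$ is the angle
between them. Then $(\Gamma_n,\Lambda)$ is a Heisenberg uniqueness pair.

\noindent{\rm(c)} The set of pairs of lattices for which uniqueness holds is
closed.
\end{cor}

\begin{rem}
For $n=1$, both (a) and (b) read $\alpha\beta\le1$, and we recover Theorem
\ref{thm-HM}. For $n\ge2$, part (a) shows that there are crosses of arbitrarily
high density for which uniqueness fails. Even the relative position of the two
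lattices matters. Take $L_1=L_2=s\Z^2$ with $2+\sqrt2\le s^2<4$. Uniqueness
fails by (a), but it holds by (b) once $L_2$ is rotated through the angle
$\pi/4$.
\end{rem}

\subsection{Sums of automorphic functions}
By stereographic projection, we identify $\R^n\cup\{\infty\}$ with the unit
sphere $\Sp\subset\R^{n+1}$. Let $\sigma$ be normalized surface measure on
$\Sp$, and let $\Mob(n)$ be the full M\"obius group of $\Sp$. For a countable
subgroup $H$ with a unitary character $\chi$, we put
\[
L^\infty(H,\chi):=\{\varphi\in L^\infty(\sigma):\,
\varphi\circ h=\chi(h)\varphi\text{ for all }h\in H\}.
\]
Theorem \ref{thm-main} comes from our second main result, in which the groups
need not be parabolic, geometrically finite, or even finitely generated.

\begin{thm}
\label{thm-auto}
Let $G_1,G_2$ be nontrivial discrete subgroups of $\Mob(n)$ with unitary
characters $\chi_1,\chi_2$, and put
$\mathcal S:=L^\infty(G_1,\chi_1)+L^\infty(G_2,\chi_2)$.

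\noindent{\rm(a)} If $(G_1,G_2)$ is free and discrete, then $\mathcal S$ is
weak-star dense in $L^\infty(\sigma)$.

\noindent{\rm(b)} Suppose that $G_1,G_2$ are infinite. If the pair is not free,
or if the closure of the group it generates contains the identity component of
$\Mob(n)$, then $\mathcal S$ is annihilated by an infinite-dimensional subspace
of $C^\infty(\Sp)$.
\end{thm}

Part (a) is proved in Sections \ref{sec-transfer} and \ref{sec-density}, and
part (b) in Section \ref{sec-nonuniq}. For infinite groups which generate a
Zariski dense group, the two parts cover all cases. Since the annihilators in
(b) are bounded, the same criterion then decides whether $\mathcal S$ is dense
in $L^p(\sigma)$, $1\le p<+\infty$.

The simplest two-dimensional instance already has an intricate threshold.
The set of $\lambda\in\C\setminus\{0\}$ for which $z\mapsto z+1$ and
$z\mapsto z/(1+\lambda z)$ freely generate a discrete group is the
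\emph{closed Riley slice}. See Keen and Series \cite{KS} and Ohshika and
Miyachi \cite{OM} for this set and its fractal-like boundary. We use the inner
product $\re(\bar z\xi)$ on $\C$.

\begin{cor}
\label{cor-Riley}
Fix $\lambda\in\C\setminus\{0\}$. The complex hyperbola $zw=1$ and the set
\[
\{(\xi,0):\,\re\xi\in2\Z\}\cup\{(0,\eta):\,\re(\bar\lambda\eta)\in2\Z\}
\]
form a Heisenberg uniqueness pair in $\C^2$ if and only if $\lambda$ lies in
the closed Riley slice.
\end{cor}

\subsection{Hyperbolas of higher rank}
There are other natural inversions. For them, a theorem of Benoist and Miquel
\cite{BM} excludes free and discrete pairs, with the following consequence.

\begin{thm}
\label{thm-rank}
Let $\Gamma$ be the graph of one of the following maps:

\noindent{\rm(i)} $t\mapsto t/Q(t)$, where $Q$ is a nondegenerate indefinite
quadratic form on $\R^n$, $n\ge3$;

\noindent{\rm(ii)} $t\mapsto t^{-1}$, on the real $m\times m$ matrices, $m\ge2$.

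\noindent Then $\AC(\Gamma;\Lambda)$ is infinite-dimensional for every
lattice-cross $\Lambda$.
\end{thm}

Corollary \ref{cor-Riley} and Theorem \ref{thm-rank} are proved in Section
\ref{sec-spanning}.

\subsection{The method and its sources}
It was noted in \cite{HM1} that the group is discrete and free when
$\alpha\beta\le1$. There, this served to study the intersection of the two
spaces of automorphic functions. Radchenko and Stoller \cite{RS} met the same
two conditions for subgroups of $\mathrm{PSL}_2(\R)^n$, in a problem on Fourier
interpolation. They proved that freeness is necessary in their setting, and
argued that discreteness might be necessary too. Our treatment of relations in
Subsection \ref{subsec-relations} follows their idea.

For Theorem \ref{thm-auto}(a), we follow \cite{HM1,HM2} in reducing the problem
to the absence of integrable fixed points for a transfer operator. A general
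discrete group comes with no Gauss-type map, and we replace the interval by a
measurable partition of unity obtained from amenability, in the spirit of
Zimmer \cite{Zim} and Adams \cite{Ada}. This partition has no known
regularity, so the usual theory of expanding maps is unavailable. The main step
is Proposition \ref{prop-conical}, a density point argument inspired by
Sullivan \cite{Sul}. It allows us to compare a hypothetical fixed point with
the M\"obius invariant measure on pairs of points. The relevant part of that
measure has infinite mass \emph{because the sphere is connected}, which
explains the infinite mass of $(1-x^2)^{-1}\diff x$.

For part (b), we build an expanding transfer operator out of group elements,
and use an inequality of Lasota-Yorke type \cite{LY}.

\section{Background material: M\"obius maps and free products}

\subsection{M\"obius maps of the sphere}
We refer to \cite[Chapter 1]{Nic}. Each $\gamma\in\Mob(n)$ extends to the unit
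ball. We put
\[
z_\gamma:=\gamma^{-1}(0),\qquad z_\gamma^*:=\gamma(0),\qquad
d_\gamma:=1-|z_\gamma|^2=1-|z_\gamma^*|^2.
\]
The conformal factor and the Jacobian of $\gamma$ at $x\in\Sp$ are
\[
|\gamma'(x)|=\frac{d_\gamma}{|x-z_\gamma|^2},\qquad J_\gamma(x)=|\gamma'(x)|^n.
\]
The chain rule for $\gamma^{-1}\circ\gamma$ gives
\begin{equation}
\label{eq-product}
|x-z_\gamma|\,|\gamma x-z^*_\gamma|=d_\gamma,\qquad x\in\Sp.
\end{equation}
Since $|\gamma x-\gamma y|^2=|\gamma'(x)||\gamma'(y)||x-y|^2$, the measure
\[
\diff\omega(x,y):=\frac{\diff\sigma(x)\diff\sigma(y)}{|x-y|^{2n}}
\]
is invariant under $(x,y)\mapsto(\gamma x,\gamma y)$. In a discrete group, only
finitely many elements have $d_\gamma$ above a given positive bound.

The group acts on densities by
$\Uop_\gamma u:=(u\circ\gamma^{-1})J_{\gamma^{-1}}$, so that
\[
\int\varphi\,\Uop_\gamma u\,\diff\sigma
=\int(\varphi\circ\gamma)\,u\,\diff\sigma.
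\]
We write $B(z,r):=\{y\in\Sp:|y-z|\le r\}$ for $z\in\R^{n+1}$. Then
$\sigma(B(z,r))\le Cr^n$, and $\sigma(B(z,r))\ge cr^n$ if $z\in\Sp$ and $r\le1$.
Here and in Section \ref{sec-transfer}, $c,C$ denote positive constants which
depend only on $n$. Our groups are countable, so we may discard an invariant
null set and use almost everywhere relations along whole orbits.

\subsection{Reduced words}
A nontrivial element of $G_1*G_2$ is a reduced word $g_m\cdots g_1$, whose
letters come alternately from $G_1\setminus\{1\}$ and $G_2\setminus\{1\}$.
It has \emph{type} $(i,j)$ if $g_m\in G_i$ and $g_1\in G_j$. We then also say
that it \emph{ends in} $G_j$.

\begin{lem}
\label{lem-types}
Let $G_1,G_2$ be infinite subgroups of a Lie group, and suppose that the pair
is not both free and discrete. Then for each type, there is a sequence of words
of that type whose values tend to the identity.
\end{lem}

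\begin{proof}
There are nontrivial words $\varepsilon_k$ whose values tend to the identity.
After passing to a subsequence and possibly to inverses, they all have the same
type, which is $(1,1)$, $(2,2)$, or $(1,2)$. In the last case, fix two distinct
elements of $G_1\setminus\{1\}$. For each $k$, conjugation by one of them turns
$\varepsilon_k$ into a word of type $(1,1)$. So we obtain type $(1,1)$ or
$(2,2)$. Conjugation by a fixed letter from the other group gives the other of
these two types, and products give the mixed types.
\end{proof}

\subsection{Ping-pong partitions}

\begin{defn}
Let $G_1,G_2$ be countable subgroups of $\Mob(n)$. A \emph{ping-pong partition}
is a pair of measurable functions $a,b\ge0$ on $\Sp$ such that, a.e.,
\begin{equation}
\label{eq-pp}
a+b=1,\qquad\sum_{g\in G_1}a\circ g\le1,\qquad\sum_{h\in G_2}b\circ h\le1.
\end{equation}
\end{defn}

The two inequalities may be rewritten as
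\begin{equation}
\label{eq-pp2}
\sum_{g\in G_1\setminus\{1\}}a\circ g\le b,\qquad
\sum_{h\in G_2\setminus\{1\}}b\circ h\le a.
\end{equation}

\begin{prop}
\label{prop-pp}
Every free and discrete pair in $\Mob(n)$ has a ping-pong partition.
Conversely, a pair of infinite groups which has a ping-pong partition is free
and discrete.
\end{prop}

\begin{proof}
Suppose that $G=G_1*G_2$ is discrete, and let $D\subset\Mob(n)$ be a Borel
fundamental domain for its left action. Let $F\subset G$ consist of the words
whose leftmost letter is in $G_1$. The sets $hF$, $h\in G_2$, are pairwise
disjoint, and so are the sets $g(G\setminus F)$, $g\in G_1$. Hence
$b=1_{FD}$ and $a=1-b$ satisfy \eqref{eq-pp} as functions on $\Mob(n)$, with
$G$ acting from the left.

The nonnegative solutions of \eqref{eq-pp} in $L^\infty(\Mob(n))^2$ therefore
form a nonempty weak-star compact convex set. Right translations act on it
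affinely and continuously. The stabilizer $P$ of a point of $\Sp$ is isomorphic
to the group of similarities of $\R^n$. It is amenable, so it has a fixed point
in this set (see \cite[Chapter 4]{Zim}). The fixed point descends to
$\Mob(n)/P=\Sp$, and is the required partition.

Conversely, let $(a,b)$ be a partition. Repeated use of \eqref{eq-pp2} shows
that $a\circ\varepsilon\le b$ for words $\varepsilon$ of type $(1,1)$, and
$b\circ\varepsilon\le a$ for words of type $(2,2)$. If the pair were not free
and discrete, Lemma \ref{lem-types} and a passage to the limit in $L^1$ would
give $a\le b\le a$. But $a=\frac12$ violates \eqref{eq-pp} when $G_1$ is
infinite.
\end{proof}

\section{The subtransfer operator of a discrete free product}
\label{sec-transfer}

\subsection{Definition and basic properties}
In this section, $(G_1,G_2)$ is a free and discrete pair of nontrivial
subgroups of $\Mob(n)$, with a ping-pong partition $(a,b)$. We put
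$A:=\{a>0\}$ and
\[
\calW:=\{gh:\,g\in G_1\setminus\{1\},\ h\in G_2\setminus\{1\}\}.
\]
Let $\calW^k$ be the set of products of $k$ elements of $\calW$. By freeness,
such a product determines its factors, and the sets $\calW^k$ are pairwise
disjoint. By discreteness, it follows that
\begin{equation}
\label{eq-dsmall}
\sup_{\gamma\in\calW^k}d_\gamma\to0\quad\text{as }k\to+\infty.
\end{equation}
Iteration of \eqref{eq-pp2} gives
\begin{equation}
\label{eq-sums}
\sum_{\gamma\in\calW^k}a\circ\gamma\le a,\qquad
\sum_{\gamma\in\calW^k}b\circ\gamma^{-1}\le b.
\end{equation}
The \emph{subtransfer operator} and its powers are
\[
\Tope:=\sum_{\gamma\in\calW}\Uop_\gamma,\qquad
\Tope^k=\sum_{\gamma\in\calW^k}\Uop_\gamma.
\]
By \eqref{eq-sums}, $\gamma^{-1}A\subset A$ for $\gamma\in\calW$, so the values
of $\Tope u$ on $A$ depend only on those of $u$ on $A$. The same inequality
shows that $\Tope$ is a positive contraction on $L^1_a:=L^1(A,a\,\diff\sigma)$.

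If $n=1$, $\Lambda_1=\Z$, and $\Lambda_2=\beta\Z$ with $\beta\le1$, we may take
for $a$ the characteristic function of $]\!-\!1,1[$. Then $\Tope$ is the square
of the operator $\Tope_\beta$ of \cite{HM2}.

\begin{thm}
\label{thm-nofixed}
The operator $\Tope$ has no nonzero fixed point in $L^1_a$.
\end{thm}

If $\Tope u=u$, then $|u|\le\Tope|u|$, and so $\Tope|u|=|u|$ because $\Tope$ is
a contraction. We must therefore rule out \emph{invariant densities}, that is,
functions $\rho\ge0$ on $A$ with $\Tope\rho=\rho$ and
$\int\rho a\,\diff\sigma=1$. Keeping one term of $\Tope^k\rho$, we see that an
invariant density satisfies
\begin{equation}
\label{eq-oneterm}
\rho(x)\le\rho(\gamma x)J_\gamma(x)\qquad
\text{if }\gamma\in\calW^k\text{ and }\gamma x\in A.
\end{equation}

\subsection{Nontangential approach}
For $\delta>0$ and $u\in L^1_a$, we put
\[
\calC^\delta_k(u):=\sum_{\gamma\in\calW^k}
\int_{\{x:\,|\gamma x-z_\gamma^*|\ge\delta\}}u(x)\,a(\gamma x)\,\diff\sigma(x).
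\]
By \eqref{eq-sums}, this is a linear functional of norm at most $1$. By
\eqref{eq-product}, the condition on $x$ means that
$|x-z_\gamma|\le d_\gamma/\delta$. In other words, $z_\gamma$ lies in a fixed
nontangential region at $x$.

\begin{prop}
\label{prop-conical}
If $\rho$ is an invariant density, there is a $\delta>0$ such that
$\calC_k^\delta(\rho)\ge\frac12$ for all large $k$.
\end{prop}

\begin{proof}
Write $\diff\nu:=\rho a\,\diff\sigma$. Choose $0<\kappa<1$ so that the set
\[
K_0:=\{a\ge\kappa,\ \kappa\le\rho\le1/\kappa\}
\]
has $\nu(K_0)>\frac78$. Let $0<\theta<1$ and $\epsilon>0$ be parameters, to be
fixed below in terms of $\kappa$ and $n$ only. By the Lebesgue density theorem
and Egorov's theorem, there are $K\subset K_0$ with $\nu(K)>\frac78$ and
$0<\delta<\frac13$ such that
\begin{equation}
\label{eq-egorov}
\sigma(B(y,r)\setminus K_0)\le\epsilon r^n,\qquad y\in K,\ 0<r\le3\delta.
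\end{equation}
Consider the exceptional sets
\[
E_\gamma:=\{x\in K:\,\gamma x\in K,\ |\gamma x-z^*_\gamma|<\delta\}.
\]
We claim that for large $k$ and all $\gamma\in\calW^k$,
\begin{equation}
\label{eq-claim}
\sigma(E_\gamma)\le\frac{C\theta^n}{\kappa}\int a\circ\gamma\,\diff\sigma.
\end{equation}

Assume that $E_\gamma$ is nonempty, and drop the subscript from
$d_\gamma,z_\gamma,z_\gamma^*$. For $x\in E_\gamma$, \eqref{eq-oneterm} gives
$J_\gamma(x)\ge\kappa^2$, that is, $|x-z|^2\le\kappa^{-2/n}d$. By
\eqref{eq-dsmall}, we have $|x-z|\le\theta/2$ once $k$ is large, uniformly in
$\gamma$ and $x$. In view of \eqref{eq-product}, the number
\[
s:=\inf_{x\in E_\gamma}|\gamma x-z^*|
\]
then satisfies $2d/\theta\le s<\delta$, and $E_\gamma\subset B(z,d/s)$. Thus
\begin{equation}
\label{eq-upper}
\sigma(E_\gamma)\le C(d/s)^n.
\end{equation}

Next, let $\Delta:=B(z^*,\theta s)$. As $1-|z^*|\le d\le\theta s/2$, this set
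contains $B(z^*/|z^*|,\theta s/2)$, and so $\sigma(\Delta)\ge c(\theta s)^n$.
There is a point $y\in K$ with $|y-z^*|\le2s$, and then $\Delta\subset B(y,3s)$.
By \eqref{eq-egorov}, $\sigma(\Delta\setminus K_0)\le\epsilon(3s)^n$. We take
$\epsilon:=\frac12c(\theta/3)^n$, and obtain
$\sigma(\Delta\cap K_0)\ge\frac12c(\theta s)^n$. On $\Delta$ we have
$J_{\gamma^{-1}}\ge d^n(\theta s)^{-2n}$. Hence
\[
\int a\circ\gamma\,\diff\sigma=\int aJ_{\gamma^{-1}}\diff\sigma
\ge\frac{c\kappa}{2}\Big(\frac{d}{\theta s}\Big)^n.
\]
Together with \eqref{eq-upper}, this proves \eqref{eq-claim}.

Now give $\calW^k\times\Sp$ the measure $\rho(x)a(\gamma x)\diff\sigma(x)$.
Since $\Tope^k\rho=\rho$, it is a probability measure under which $\gamma x$
has law $\nu$. By \eqref{eq-sums}, the law of $x$ is at most $\nu$. The events
$x\notin K$ and $\gamma x\notin K$ thus have probability at most $\frac18$ each.
By \eqref{eq-claim} and \eqref{eq-sums}, the event $x\in E_\gamma$ has
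probability at most
\[
\frac1\kappa\sum_{\gamma\in\calW^k}\sigma(E_\gamma)\le\frac{C\theta^n}{\kappa^2}.
\]
We fix $\theta$ so that this is at most $\frac14$. Outside these three events,
$|\gamma x-z^*_\gamma|\ge\delta$.
\end{proof}

\subsection{Ergodicity}

\begin{prop}
\label{prop-ergodic}
If $\rho$ is an invariant density, then $\rho>0$ a.e. on $A$. Moreover, for
every $u\in L^1_a$,
\[
\frac1N\sum_{j=0}^{N-1}\Tope^ju\to\rho\int ua\,\diff\sigma
\quad\text{in }L^1_a\text{ as }N\to+\infty.
\]
\end{prop}

\begin{proof}
Let $Y:=\{x\in A:\rho(x)>0\}$, and take $\delta$ from Proposition
\ref{prop-conical}. Let $Y_k$ be the set of $x\in Y$ such that
$|x-z_\gamma|\le d_\gamma/\delta$ for some $\gamma\in\calW^k$. By
\eqref{eq-sums}, $\int_{Y_k}\rho a\,\diff\sigma\ge\calC_k^\delta(\rho)\ge\frac12$
for large $k$. So the points which belong to infinitely many $Y_k$ form a set
of positive measure, and one of them, say $x$, is a density point of $Y$.

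Along a sequence of elements $\gamma\in\bigcup_k\calW^k$, we now have
$d_\gamma\to0$ and $|x-z_\gamma|\le d_\gamma/\delta$. For $y\in\Sp$ we have
$|y-z_\gamma|\ge d_\gamma/2$, and hence
$d_\gamma+|y-x|\le(3+2/\delta)|y-z_\gamma|$. It follows that
\[
\sigma\big(\gamma(\Sp\setminus Y)\big)=\int_{\Sp\setminus Y}J_\gamma\diff\sigma
\le\Big(3+\frac2\delta\Big)^{2n}\int_{\Sp\setminus Y}
\frac{d_\gamma^n\,\diff\sigma(y)}{(d_\gamma+|y-x|)^{2n}}\to0,
\]
since $x$ is a density point of $Y$. By \eqref{eq-oneterm},
$A\setminus Y\subset\gamma(\Sp\setminus Y)$. So $A\setminus Y$ is a null set.

Let $u$ be a real fixed point of $\Tope$. Then $|u|$ is fixed, and so are the
positive and negative parts of $u$. By what we just proved, one of these parts
vanishes. We apply this to $u-\rho\int ua\,\diff\sigma$, and find that $\rho$
spans the space of fixed points.

The operator $u\mapsto\rho^{-1}\Tope(\rho u)$ is a contraction on $L^1$ and on
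$L^\infty$ of the probability measure $\rho a\,\diff\sigma$. By the mean ergodic
theorem, the averages in the statement converge in $L^1_a$ to a fixed point,
that is, to a multiple of $\rho$. Finally,
\[
\int\rho\Big(a-\sum_{\gamma\in\calW}a\circ\gamma\Big)\diff\sigma
=\int(\rho-\Tope\rho)\,a\,\diff\sigma=0.
\]
As $\rho>0$, we get $\sum_{\gamma\in\calW}a\circ\gamma=a$ a.e. Hence $\Tope$
preserves integrals against $a\,\diff\sigma$, which identifies the multiple.
\end{proof}

\subsection{The invariant measure of infinite mass}
The next lemma is a form of the known fact that a nontrivial characteristic
function cannot have vanishing mean oscillation on a connected space; compare
\cite{Bre}.

\begin{lem}
\label{lem-infinite}
We have $\iint a(x)b(y)\,\diff\omega(x,y)=+\infty$.
\end{lem}

\begin{proof}
Suppose that the integral is finite. Let $a_r(p)$ be the mean of $a$ over
$B(p,r)$, which is a continuous function of $p\in\Sp$. Then
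\[
a_r(p)(1-a_r(p))\le C\iint_{|x-y|\le2r}a(x)b(y)\,\diff\omega(x,y)\to0
\]
uniformly in $p$ as $r\to0$. Since $\Sp$ is connected, for small $r$ the
function $a_r$ is either uniformly close to $0$ or uniformly close to $1$. It
has the same integral as $a$. So $a=0$ a.e. or $a=1$ a.e. Both possibilities
violate \eqref{eq-pp}, as the groups are nontrivial.
\end{proof}

On the line, with $a$ the characteristic function of $]\!-\!1,1[$, integration
in $y$ gives $\int_{|y|>1}(x-y)^{-2}\diff y=2/(1-x^2)$. This is the invariant
density of infinite mass used in \cite{HM1,HM2}.

\begin{proof}[Proof of Theorem \ref{thm-nofixed}]
Suppose that $\rho$ is an invariant density, and take $\delta$ from Proposition
\ref{prop-conical}. For measurable $v\ge0$ on $\Sp\times\Sp$, we put
\[
\Rop v(x,y):=\sum_{\gamma\in\calW}v(\gamma^{-1}x,\gamma^{-1}y),\qquad
\bar v(x):=\int\frac{v(x,y)}{|x-y|^{2n}}\diff\sigma(y).
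\]
The invariance of $\omega$ gives $\overline{\Rop v}=\Tope\bar v$. We call $v$
\emph{admissible} if $0\le v(x,y)\le b(y)$ and $\bar v\in L^1_a$. Admissibility
is preserved by averages, and by \eqref{eq-sums} it is preserved by $\Rop$.

We first show that every admissible $v$ satisfies
\begin{equation}
\label{eq-admissible}
\limsup_{k\to+\infty}\calC_k^\delta(\bar v)\le(2/\delta)^{2n}.
\end{equation}
Fix $r>0$, and let $k$ be so large that $d_\gamma\le r\delta/4$ on $\calW^k$.
Suppose that $\gamma\in\calW^k$, $|x-y|\ge r$, and
$|\gamma x-z_\gamma^*|\ge\delta$. By \eqref{eq-product}, $|x-z_\gamma|\le r/4$.
Hence $|y-z_\gamma|\ge r/2$, and so $|\gamma y-z^*_\gamma|\le\delta/2$. We
conclude that $|\gamma x-\gamma y|\ge\delta/2$. Since $\Rop^kv\le1$, it follows
from the invariance of $\omega$ and from \eqref{eq-sums} that
\begin{align*}
(2/\delta)^{2n}&\ge\iint_{|x-y|\ge\delta/2}a(x)\,\Rop^kv\,\diff\omega
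=\sum_{\gamma\in\calW^k}\iint_{|\gamma x-\gamma y|\ge\delta/2}
a(\gamma x)\,v\,\diff\omega\\
&\ge\calC^\delta_k(\bar v)-\iint_{|x-y|<r}a(x)\,v\,\diff\omega.
\end{align*}
The last integral tends to $0$ with $r$, because $\bar v\in L^1_a$. This proves
\eqref{eq-admissible}.

For $\epsilon>0$, the function $v_\epsilon(x,y):=b(y)1_{|x-y|\ge\epsilon}$ is
admissible. Put $I_\epsilon:=\int\bar v_\epsilon a\,\diff\sigma$, and apply
\eqref{eq-admissible} to $v:=N^{-1}\sum_{j<N}\Rop^jv_\epsilon$. By Proposition
\ref{prop-conical},
\[
\tfrac12I_\epsilon\le\limsup_{k\to+\infty}\calC^\delta_k(I_\epsilon\rho)
\le(2/\delta)^{2n}
+\Big\|I_\epsilon\rho-\frac1N\sum_{j=0}^{N-1}\Tope^j\bar v_\epsilon\Big\|_{L^1_a}.
\]
By Proposition \ref{prop-ergodic}, the norm tends to $0$ as $N\to+\infty$. So
$I_\epsilon\le2(2/\delta)^{2n}$ for every $\epsilon$. As $\epsilon\to0$, this
contradicts Lemma \ref{lem-infinite}.
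\end{proof}

\section{Weak-star density for discrete free products}
\label{sec-density}

\subsection{A periodization inequality}
The following lemma does not require $H$ to have a fundamental domain on the
sphere.

\begin{lem}
\label{lem-period}
Let $H\subset\Mob(n)$ be a countable group with a unitary character $\chi$, and
suppose that $f\in L^1(\sigma)$ annihilates $L^\infty(H,\chi)$. Then
$2|f|\le M$ a.e., where $M:=\sum_{h\in H}\Uop_h|f|$.
\end{lem}

\begin{proof}
We have $\Uop_hM=M$ for $h\in H$, so the set $Y:=\{0<M<+\infty\}$ is invariant.
Off $Y$ there is nothing to prove. For bounded $\psi$, the function
\[
\varphi:=\frac{1_Y}{M}\sum_{h\in H}\chi(h)\,\Uop_h(\psi|f|)
\]
is bounded. It lies in $L^\infty(H,\chi)$, by the rule
$(p/q)\circ h=\Uop_{h^{-1}}p/\Uop_{h^{-1}}q$. The same rule and a change of
variables in each term give
\[
0=\int f\varphi\,\diff\sigma
=\int_Y\psi\,\frac{|f|}{M}\sum_{h\in H}\chi(h)\,\Uop_{h^{-1}}f\,\diff\sigma,
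\]
with absolute convergence. As $\psi$ is arbitrary, the last sum vanishes a.e. on
$Y\cap\{f\ne0\}$. We isolate the term $h=1$, and get $|f|\le M-|f|$.
\end{proof}

\subsection{Reduction to the subtransfer operator}

\begin{proof}[Proof of Theorem \ref{thm-auto}(a)]
Let $f\in L^1(\sigma)$ annihilate $\mathcal S$. We must show that
$\rho:=|f|$ vanishes. Put $M_i:=\sum_{g\in G_i}\Uop_g\rho$, and take a ping-pong
partition $(a,b)$ from Proposition \ref{prop-pp}. By Lemma \ref{lem-period} and
\eqref{eq-pp},
\[
2\int\rho a\,\diff\sigma\le\int M_1a\,\diff\sigma
=\int\rho\sum_{g\in G_1}a\circ g\,\diff\sigma\le\int\rho\,\diff\sigma.
\]
The same holds with $b,M_2,G_2$ in place of $a,M_1,G_1$. Since $a+b=1$, adding
the two chains shows that we have equality throughout. Hence
$\int\rho\,\diff\sigma=2\int\rho a\,\diff\sigma$, and
\[
\rho=\sum_{g\in G_1\setminus\{1\}}\Uop_g\rho\ \text{ on }\{a>0\},\qquad
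\rho=\sum_{h\in G_2\setminus\{1\}}\Uop_h\rho\ \text{ on }\{b>0\}.
\]
If $a(y)>0$ and $g\in G_1\setminus\{1\}$, then $b(g^{-1}y)\ge a(y)>0$ by
\eqref{eq-pp2}. So we may insert the second identity into each term of the
first, and obtain $\rho=\Tope\rho$ on $A$. By Theorem \ref{thm-nofixed},
$\rho a=0$ a.e. Therefore $\int\rho\,\diff\sigma=0$.
\end{proof}

\section{Annihilating densities from relations and from expansion}
\label{sec-nonuniq}

\subsection{The setting}
With Theorem \ref{thm-rank} in mind, we let a Lie group $\calG$ act faithfully
and real-analytically on a compact connected manifold $X$ of positive
dimension. We fix a Riemannian metric with volume $\sigma$, and define
$\Uop_\gamma$ and $L^\infty(H,\chi)$ as before. Let $G_1,G_2\subset\calG$ be
countably infinite groups with unitary characters $\chi_1,\chi_2$, and let $G$
be the group they generate. We write $\mathcal N_i$ for the space of functions
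in $C^\infty(X)$ which annihilate $L^\infty(G_i,\chi_i)$.

We say that $\gamma$ \emph{expands at} $x$ if $|D\gamma(x)v|>2|v|$ for all
nonzero tangent vectors $v$ at $x$. This is an open condition on $(\gamma,x)$.

\begin{prop}
\label{prop-nonuniq}
The space $\mathcal N_1\cap\mathcal N_2$ is infinite-dimensional in each of the
following cases:

\noindent{\rm(i)} the pair $(G_1,G_2)$ is not free;

\noindent{\rm(ii)} the pair is free but not discrete, and at each point of $X$
some element of $G$ expands.
\end{prop}

By analyticity, the fixed points of a nontrivial element form a null set. We
may therefore fix, for the rest of this section, a point $x_0\in X$ whose
stabilizer in $G$ is trivial.

\subsection{Relations}
\label{subsec-relations}

\begin{proof}[Proof of Proposition \ref{prop-nonuniq}, case (i)]
Consider the bipartite graph whose vertices are the cosets $G_1\gamma$ and
$G_2\gamma$, and where each $\gamma\in G$ is an edge joining $G_1\gamma$ to
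$G_2\gamma$. It is infinite and connected. A reduced word with value $1$ gives a
walk without backtracking which repeats an edge, so the graph has a cycle,
possibly of length two. Right translations are transitive on the edges, so
there is a second, different cycle. Joining the two, we get a finite subgraph
with more edges than vertices. Let $F\subset G$ be its set of edges.

For each vertex $G_i\gamma_0$ of the subgraph, we impose the equation
\[
\sum_{\gamma\in F\cap G_i\gamma_0}c_\gamma\,\chi_i(\gamma\gamma_0^{-1})=0.
\]
There are more unknowns than equations, so there is a nonzero solution
$(c_\gamma)_{\gamma\in F}$. The equations imply that
$\sum_\gamma c_\gamma\,\varphi\circ\gamma=0$ for
$\varphi\in L^\infty(G_i,\chi_i)$, $i=1,2$. Hence
$\sum_\gamma c_\gamma\Uop_\gamma u\in\mathcal N_1\cap\mathcal N_2$ for every
smooth $u$. Choose a neighborhood $O$ of $x_0$ whose images $\gamma O$,
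$\gamma\in F$, are disjoint. Then $\sum_\gamma c_\gamma\Uop_\gamma$ is injective
on $C_c^\infty(O)$.
\end{proof}

\subsection{An expanding transfer operator}
We now assume (ii). By freeness, $\chi_1$ and $\chi_2$ extend to a character
$\chi$ of $G$. Then $\Vop_\gamma:=\overline{\chi(\gamma)}\,\Uop_\gamma$ is a
representation of $G$, and
\begin{equation}
\label{eq-cobound}
(\Vop_g-\id)u\in\mathcal N_i,\qquad g\in G_i,\ u\in C^\infty(X).
\end{equation}
For a reduced word $\gamma=g_m\cdots g_1$, we call $\pi_j:=g_j\cdots g_1$,
$1\le j\le m$, its \emph{partial products}.

\begin{lem}
\label{lem-avoid}
For each $x\in X$, there is a $\gamma\in G$ which expands at $x$, and none of
whose partial products sends $x$ to $x_0$.
\end{lem}

\begin{proof}
Let $\gamma_0\in G$ expand at $x$. If $x=x_0$ or $x\notin Gx_0$, we take
$\gamma=\gamma_0$. Otherwise $x=hx_0$, where the word $h$ ends in $G_i$, say.
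Choose $i'$ such that $\gamma_0h$ does not end in $G_{i'}$. By Lemma
\ref{lem-types}, there is a word $\varepsilon$ of type $(i',i)$ so close to the
identity that $\gamma:=\gamma_0h\varepsilon h^{-1}$ expands at $x$. The word
$\gamma h=\gamma_0h\varepsilon$ ends in $G_i$.

Write $\gamma=g_m\cdots g_1$, and suppose that $\pi_jx=x_0$. Then
$h=\pi_j^{-1}$, so that $g_j\in G_i$. But then $\gamma h=g_m\cdots g_{j+1}$ is
empty or ends in the other group, a contradiction.
\end{proof}

By the lemma and compactness, we find finitely many $\gamma_l\in G$ and a smooth
partition of unity $\sum_l\psi_l=1$, $\psi_l\ge0$, such that $\gamma_l$ expands
on $\supp\psi_l$, and $x_0\notin\pi(\supp\psi_l)$ for each partial product $\pi$
of $\gamma_l$. Fix $h_i\in G_i\setminus\{1\}$ for $i=1,2$. For a small enough
neighborhood $O$ of $x_0$, we then have
\begin{equation}
\label{eq-avoid}
O\cap\pi(\supp\psi_l)=\emptyset,\qquad O\cap h_iO=\emptyset,
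\end{equation}
for all these $l$, $\pi$, and $i$. We define the transfer operator
\[
\Pop u:=\sum_l\Vop_{\gamma_l}(\psi_lu).
\]

\begin{lem}
\label{lem-fredholm}
The space $(\id-\Pop)C^\infty(X)$ has finite codimension in $C^\infty(X)$.
\end{lem}

\begin{proof}
We work in the Sobolev spaces $W^{k,1}(X)$, $k\ge1$. The derivative of
$\gamma_l^{-1}$ has norm at most $\frac12$ on $\gamma_l(\supp\psi_l)$. The chain
rule, a change of variables, and $\sum_l\psi_l=1$ give
\[
\|\nabla^k\Pop u\|_{L^1}\le2^{-k}\|\nabla^ku\|_{L^1}+C_k\|u\|_{W^{k-1,1}}.
\]
Consequently, for $0\le s\le1$,
\[
\|u\|_{W^{k,1}}\le C_k'\big(\|(\id-s\Pop)u\|_{W^{k,1}}+\|u\|_{W^{k-1,1}}\big).
\]
The inclusion $W^{k,1}\subset W^{k-1,1}$ is compact, so $\id-s\Pop$ has closed
range and finite-dimensional kernel on $W^{k,1}$. The index of such operators is
locally constant \cite[Chapter IV, \S5]{Kat}. Hence $\id-\Pop$ is Fredholm of
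index $0$ on each $W^{k,1}$.

As $k$ grows, the kernels decrease, while the annihilators of the ranges,
viewed as spaces of distributions, increase. Their dimensions agree, so neither
depends on $k$. A smooth function killed by this fixed finite-dimensional space
of distributions has a preimage in every $W^{k,1}$. These preimages differ by
elements of the common kernel, so they belong to all the $W^{k,1}$, and are
smooth.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-nonuniq}, case (ii)]
By Lemma \ref{lem-fredholm}, for all $u$ in a subspace of finite codimension in
$C^\infty_c(O)$, there is a smooth $w$ with
\begin{equation}
\label{eq-w}
w-\Pop w=\Vop_{h_1}u-\Vop_{h_2}u.
\end{equation}
By \eqref{eq-avoid}, both $\Pop w$ and the right-hand side vanish on $O$, and
hence so does $w$. For $\gamma_l=g_m\cdots g_1$ we telescope, with $\pi_0:=1$:
\[
(\Vop_{\gamma_l}-\id)(\psi_lw)
=\sum_{j=1}^m(\Vop_{g_j}-\id)\Vop_{\pi_{j-1}}(\psi_lw).
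\]
Each term vanishes on $O$, and lies in $\mathcal N_1$ or in $\mathcal N_2$ by
\eqref{eq-cobound}. Summing over $l$, we get $\Pop w-w=f_1+f_2$, where
$f_i\in\mathcal N_i$ and $f_i=0$ on $O$. By \eqref{eq-w},
\[
f:=f_1+(\Vop_{h_1}-\id)u=(\Vop_{h_2}-\id)u-f_2.
\]
So $f\in\mathcal N_1\cap\mathcal N_2$, and $f=-u$ on $O$. As $u$ ranges over an
infinite-dimensional space, the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-auto}(b)]
If the pair is not free, case (i) applies. Otherwise, the closure of $G$
contains the identity component of $\Mob(n)$, so $G$ is not discrete. Each point
of $\Sp$ is fixed, with derivative $3\,\mathrm{Id}$, by a conjugate of
$t\mapsto3t$. Nearby elements of $G$ expand at that point, and case (ii)
applies.
\end{proof}

\section{The spanning problem for lattice-crosses}
\label{sec-spanning}

\subsection{Discrete or dense}
We shall use the following standard observation.

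\begin{lem}
\label{lem-dense}
Let $\calG$ be a Lie group with simple Lie algebra $\mathfrak g$. Suppose that a
subgroup $G$ contains $\exp Z$ for all $Z$ in a set of $\mathrm{ad}$-nilpotent
elements which generates $\mathfrak g$ as a real Lie algebra. Then $G$ is
discrete, or its closure contains the identity component of $\calG$.
\end{lem}

\begin{proof}
The Lie algebra of the closure is invariant under
$\mathrm{Ad}(\exp Z)^m=\exp(m\,\mathrm{ad}Z)$ for all integers $m$. This is a
polynomial in $m$, so the Lie algebra is invariant under $\mathrm{ad}Z$. It is
therefore an ideal, and equals $\{0\}$ or $\mathfrak g$.
\end{proof}

\subsection{The Euclidean inversion}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The absolutely continuous measures $\mu$ on $\Gamma_n$ correspond to the
functions $f\in L^1(\R^n)$, by
\[
\hat\mu(\xi,\eta)=\int_{\R^n}
\e^{\imag\pi(\langle t,\xi\rangle+\langle\iota(t),\eta\rangle)}f(t)\,\diff t.
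\]
Let $\chi_1$ and $\chi_2$ be the characters
$\ell\mapsto\e^{\imag\pi\langle\ell,\xi^0\rangle}$ and
$\ell\mapsto\e^{\imag\pi\langle\ell,\eta^0\rangle}$ of the groups
\eqref{eq-groups}. By the uniqueness theorem for Fourier series on $\R^n/L_1$,
the functions $\e^{\imag\pi\langle t,\xi\rangle}$, $\xi\in\xi^0+\Lambda_1$, span
a weak-star dense subspace of $L^\infty(G_1,\chi_1)$. In the same way, the
second arm of the cross gives $L^\infty(G_2,\chi_2)$. So, after stereographic
projection, $\AC(\Gamma_n;\Lambda)$ is the annihilator of $\mathcal S$ in
$L^1(\sigma)$.

If the pair is free and discrete, this annihilator is trivial by Theorem
\ref{thm-auto}(a). Suppose that it is not. The Lie algebra
$\mathfrak{so}(n+1,1)$ of $\Mob(n)$ is simple, and it is generated by the
infinitesimal translations and their conjugates by $\iota$. Since $L_1$ and
$L_2$ span $\R^n$, Lemma \ref{lem-dense} shows that one of the hypotheses of
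Theorem \ref{thm-auto}(b) holds. That theorem gives the remaining assertions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-density}]
By Theorem \ref{thm-main} and Proposition \ref{prop-pp}, uniqueness holds if and
only if there is a ping-pong partition $(a,b)$.

(a) Integration of \eqref{eq-pp} over period cells gives
$\int a\,\diff t\le\covol(L_1)$ and
$\int b\,|t|^{-2n}\diff t=\int b\circ\iota\,\diff t\le\covol(L_2)$. Hence, for
$R>0$,
\[
\covol(L_1)+R^{2n}\covol(L_2)\ge
\int_{\R^n}\min\{1,R^{2n}|t|^{-2n}\}\,\diff t=2v_nR^n.
\]
The choice $R^n=v_n/\covol(L_2)$ gives the first assertion. If $\ell_1,\ell_2$
are parallel, the corresponding cyclic subgroups form a free and discrete pair
in the copy of $\mathrm{PSL}_2(\R)$ which acts on their common line. The case
$n=1$ then gives $|\ell_1||\ell_2|\ge4$.

(b) Let $D_i$ be the Voronoi cell of $L_i$ at the origin. The complement of
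$D_2$ is the union of the half-spaces
$\langle t,\ell_2\rangle>\frac12|\ell_2|^2$. The inversion maps such a half-space
into the ball with center $\iota(\ell_2)$ and radius $1/|\ell_2|$. On that ball,
\[
\langle t,\ell_1\rangle\le\frac{|\ell_1|}{|\ell_2|}(1+\cos\vartheta)
\le\tfrac12|\ell_1|^2
\]
for all nonzero $\ell_1\in L_1$. So the ball lies in $D_1$. Up to a null set,
the complement of $D_1$ is therefore contained in $\iota(D_2)$, and $a=1_{D_1}$,
$b=1-a$ is a ping-pong partition.

(c) Take a convergent sequence of pairs of lattices with partitions, and pass
to a weak-star limit of the partitions. As $\gamma\mapsto\Uop_\gamma$ is strongly
continuous on $L^1(\sigma)$, the inequalities for the finite partial sums in
\eqref{eq-pp} survive in the limit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-Riley}]
Let $G_1$ and $G_2$ be generated by $g(z)=z+1$ and $h(z)=z/(1+\lambda z)$,
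respectively. By Fourier uniqueness on a cylinder, the question is whether
$\mathcal S$, formed with trivial characters, is weak-star dense. For $\lambda$
in the closed Riley slice it is, by Theorem \ref{thm-auto}(a). Let $\lambda$ lie
outside the slice.

Suppose that $\lambda\notin\R$. In the standard basis $E,F,H$ of
$\mathfrak{sl}_2(\C)$, the real Lie algebra generated by $E$ and $\lambda F$
contains $\lambda H$, $\lambda E$, and $\lambda^2F$. It thus contains $\C E$ and
$\C F$, and equals $\mathfrak{sl}_2(\C)$. By Lemma \ref{lem-dense} and Theorem
\ref{thm-auto}(b), $\mathcal S$ is not dense.

If $\lambda$ is real, then $|\lambda|<4$ by the one-dimensional case. Replacing
$h$ by its inverse if necessary, we may assume that $gh$ has trace
$2-|\lambda|$. Then $gh$ is conjugate to a rotation, so $\Uop_{gh}u=u$ for some
smooth $u>0$. The function
\[
(\Uop_h-\id)u=-(\Uop_g-\id)\Uop_hu
\]
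annihilates $\mathcal S$. It is nonzero, since a parabolic map preserves no
nonzero integrable density.
\end{proof}

\subsection{The inversions of higher rank}
The theorem of Benoist and Miquel \cite{BM}, for simple groups, reads as
follows. \emph{Let $\calG$ be a simple real algebraic Lie group of real rank at
least two. A discrete Zariski dense subgroup which contains a lattice of the
unipotent radical of a proper parabolic subgroup is a lattice in $\calG$.}

\begin{proof}[Proof of Theorem \ref{thm-rank}]
Let $\iota$ now denote the given inversion, and define $G_1,G_2$ by
\eqref{eq-groups}. In case (i), let $Q$ have signature $(p,q)$. We embed $\R^n$
in the projective quadric
\[
X:=\{[s:t:s']:\,Q(t)=ss'\}
\]
by $t\mapsto[1:t:Q(t)]$, and take $\calG=\mathrm{PO}(p+1,q+1)$. In case (ii), we
identify a matrix with its graph, a point of the Grassmannian $X$ of $m$-planes
in $\R^{2m}$, and take $\calG=\mathrm{PGL}_{2m}(\R)$.

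In both cases, $X$ is compact and connected, the vector space has full measure
in $X$, and $\calG$ has simple Lie algebra and real rank at least two. The
inversion, the translations, and the dilations extend to elements of $\calG$.
The groups $G_1,G_2$ are lattices in the unipotent radicals of two opposite
parabolic subgroups. These radicals generate the identity component of $\calG$,
so $G$ is Zariski dense in that component.

If $G$ is discrete, it is a lattice by the quoted theorem. It then has
Kazhdan's property (T), and hence finite abelianization
\cite[Chapter 1]{BHV}. The abelianization of $G_1*G_2$ is infinite, so the pair
is not free. If $G$ is not discrete, its closure contains the identity
component, by Lemma \ref{lem-dense}. This component is transitive on $X$ and
contains $t\mapsto3t$, so at each point some element of $G$ expands.

Thus Proposition \ref{prop-nonuniq} always applies. As in the proof of Theorem
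\ref{thm-main}, the densities it provides give an infinite-dimensional subspace
of $\AC(\Gamma;\Lambda)$.
\end{proof}

\end{document}
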